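\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\LS}{\Lambda^2_-\Sph^4}
\newcommand{\gtwo}{\ensuremath{\mathrm{G}_2}}
\newcommand{\Sp}{\ensuremath{\mathrm{Sp}(2)}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
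\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Laplacian flow out of cones]{Laplacian flow out of cones and through\\ the four-sphere singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth solution of Bryant's Laplacian flow coming out of a closed \gtwo-cone inherits all continuous symmetries of the cone, provided its scalar curvature is at least $-c/t$ for some $c<\frac{21}{16}$. Under a natural size condition it is also an expander. It follows that the singularity formed by the Haskins--Nordstr\"om shrinker on $\LS$ has no smooth continuation obeying this bound, on any manifold.

We then find a singular continuation. Every \Sp-invariant asymptotically conical closed \gtwo-structure on $\LS$ has a unique invariant flow through singularities, defined for all time. After the 4-sphere collapses the flow carries a non-conical singular point, which may later heal. In particular, all invariant compactly supported exact deformations of the Bryant--Salamon \gtwo-structure flow back to it, although some are singular for a whole interval of time.
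\end{abstract}

\maketitle

\section{Introduction and main results}

Haskins and Nordstr\"om \cite{HN} found a self-similar Laplacian flow on $\LS$ in which the zero section shrinks to the vertex of a cone in finite time. Haskins, Juneman and Nordstr\"om \cite{HJN} proved that no complete \Sp-invariant expander comes out of this cone. They asked whether the flow could instead be continued by a less symmetric expander, by a smooth solution that is not self-similar, or by a solution that stays singular \cite[\S1.7]{HJN}. This paper makes two contributions to these questions:
\begin{enumerate}
\item we prove a rigidity theorem for smooth flows out of an arbitrary closed cone, which excludes the first two options under an explicit lower bound on scalar curvature;
\item we show that the third option does occur, as part of an existence, uniqueness and convergence theory for \Sp-invariant flows through singularities.
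\end{enumerate}
We do not know whether the bound in (i) can be removed for non-invariant flows. No such bound is needed in (ii).

\subsection{Smooth flows out of cones}

A family of closed \gtwo-structures solves Laplacian flow if $\partial_t\varphi=\Delta_\varphi\varphi=d\tau$, where $\tau$ is the torsion 2-form \cite{Br}. It is a self-similar expanding solution when $d\tau=\lambda\varphi+\Lie_X\varphi$ with $\lambda=\frac{3}{2t}$. A \emph{closed \gtwo-cone} is $C=\R_{>0}\times\Sigma$, with $\Sigma$ closed and connected, together with a closed \gtwo-structure $\varphi_C$ such that $\Lie_E\varphi_C=3\varphi_C$ for $E=r\partial_r$.

\begin{definition}\label{def:out}
A smooth Laplacian flow $\varphi(t)$, $0<t<T$, on a connected manifold $M$ \emph{comes out of} $C$ if $C$ is identified with an open subset of $M$ so that each $M_\rho:=M\setminus\{r>\rho\}$ is a compact domain with boundary $\{r=\rho\}$, and there are constants $\Lambda$ and $C_k$ with
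\begin{equation}\label{eq:out}
|\nabla^k(\varphi(t)-\varphi_C)|\le C_k\,t\,r^{-2-k}\quad\text{on }\{r^2\ge\Lambda t\},\quad k\ge0 .
\end{equation}
\end{definition}

The norms in \eqref{eq:out} are those of the cone, and we always take $\Lambda$ so large that the two metrics are uniformly equivalent on this region. Nothing is assumed about the topology or curvature of the \emph{core} $M_{\sqrt{\Lambda t}}$.

On $C$ the form $\varphi(t)$ has the primitive $B(t)=\frac13\iota_E\varphi_C+\int_0^t\tau$. We say that the flow has \emph{small core} if, along some sequence $t_j\to0$, the form $B(t_j)$ extends from $\{r^2\ge\Lambda t_j\}$ to a primitive $B_j$ of $\varphi(t_j)$ on $M$ with
\[
\int_{M_{\sqrt{\Lambda t_j}}}(t_j+|B_j|^2)\,\vol=O(t_j^{9/2}).
\]
This is the size dictated by scaling: volume of order $t^{7/2}$ and a primitive of order $\sqrt t$.

Our main hypothesis is
\begin{equation}\label{eq:star}
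\limsup_{t\to0}\; t\,\sup_M|\tau|^2<\tfrac{21}{8}.
\end{equation}
The scalar curvature is $-\frac12|\tau|^2$, so this says that $\mathrm{Scal}\ge-c/t$ for small $t$ and some $c<\frac{21}{16}$. For an expander it says that $\sup|\tau|^2<\frac74\lambda$.

\begin{mtheorem}\label{thm:A}
Let $\varphi(t)$ be a smooth Laplacian flow that comes out of a closed \gtwo-cone $C$ and satisfies \eqref{eq:star}.
\begin{enumerate}
\item Every vector field $K$ on $\Sigma$ with $\Lie_K\varphi_C=0$ extends from $C$ to a vector field on $M$ that preserves $\varphi(t)$ for all $t$.
\item If the flow has small core, then $E$ extends to $M$ and $2t\,d\tau=3\varphi-\Lie_E\varphi$. Thus the flow is an expander.
\end{enumerate}
\end{mtheorem}

Condition \eqref{eq:star} is not perturbative. Every complete \Sp-invariant expander has $t|\tau|^2\le2$, however far its cone is from being torsion-free, and the explicit shrinker has $|t||\tau|^2\le1$ (Remark~\ref{rmk:bound}).

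Inheritance of symmetries was known for gradient asymptotically conical (AC) shrinkers, by Haskins--Khan--Payne \cite{HKP}. Their proof rests on backward uniqueness, which has no counterpart for expanders. Karigiannis--Lotay \cite{KL} treat torsion-free manifolds asymptotic to the Bryant--Salamon cones. Ricci flows out of cones are known to be self-similar or symmetric under positivity conditions on the curvature tensor \cite{SS,Ch,CLP}, while Deruelle--Ozuch--Schulze \cite{DOS} show that unstable expanders give rise to flows that are not self-similar.

The closed \Sp-invariant cones form a family $C_\ell$, $\ell>0$, described below. The cone $C_1$ is torsion-free, and the shrinker of \cite{HN} ends in $C_{1/2}$. By \cite[\S1.2]{HJN}, there is a complete invariant expander asymptotic to $C_\ell$ exactly when $\ell>1$, and it is unique up to scale.

\begin{mtheorem}\label{thm:B}
Let $\varphi(t)$ be a smooth Laplacian flow on a manifold $M$, coming out of $C_\ell$. Suppose that it satisfies \eqref{eq:star}, or that it is \Sp-invariant. Then $\ell>1$, $M=\LS$, and $\varphi(t)$ is the expander of \cite{HJN}. In particular, no such flow comes out of the shrinker cone $C_{1/2}$.
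\end{mtheorem}

This answers Questions 2 and 3 of \cite{HJN} for flows satisfying \eqref{eq:star}, and Question 3 for all invariant flows. Because no symmetry is assumed, it also applies to compact manifolds.

\begin{mcor}\label{cor:C}
Let $\varphi(t)$, $0<t<T$, be a smooth Laplacian flow on a closed manifold, satisfying \eqref{eq:star} and $|\mathrm{Rm}|+|\nabla\tau|=O(t^{-1})$. Suppose that it resolves a conical singularity with tangent cone $C_\ell$, in the following sense. The region $\{r<1\}\subset C_\ell$ is embedded in the manifold; \eqref{eq:out} holds there up to an error $o(r^{-k})$ as $r\to0$, uniformly in $t$; and $\{r=\rho\}$ bounds, on the side of smaller $r$, a compact domain of diameter $O(\rho)$ at time $\rho^2/\Lambda$. Then $\ell>1$.
\end{mcor}

\subsection{Flowing through the singularity}

Away from the zero section, an invariant closed \gtwo-structure on $\LS$ is described by the scales $x$ and $y$ of the fibre and base of $\CP^3\to\Sph^4$, as functions of arclength $s$. The cone $C_\ell$ has $y/x\equiv\ell$. We use the variables
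\[
\xi=xy^2,\qquad P=y^4-x^2y^2 .
\]
Here $\xi$ is a radial coordinate, and every function $P(\xi)$ on $\R_{>0}$ determines a closed \gtwo-structure on $\R_{>0}\times\CP^3$. The constants $P>0$ are the Bryant--Salamon structures \cite{BS}. If the structure closes smoothly, then $P(0)$ is positive and proportional to the volume of $\Sph^4$. Roughly speaking, we continue the flow by letting this volume become negative.

We say that the structure has a \emph{Heisenberg point} if $P$ lies between two negative constants near $\xi=0$. Its metric completion then adds a single point. At distance $s$ from that point $x\asymp s^{-1/3}$ and $y\asymp s^{1/3}$, and the ball of radius $s$ has volume $\asymp s^{5/3}$, so the singularity is not conical. These are the exponents of the \gtwo-holonomy metric over the complex Heisenberg group found by Gibbons--L\"u--Pope--Stelle \cite{GLPS}.

Call $P_0$ \emph{admissible} if it is continuous on $\R_{>0}$ and bounded near $0$, and $y/x$ has a limit $\ell\in(0,\infty)$ as $\xi\to\infty$. This covers the cones $C_\ell$ and all invariant AC structures on $\LS$. A \emph{generalised flow} is an invariant Laplacian flow on $\{\xi>0\}$, taken up to radial diffeomorphisms, that keeps its asymptotic cone and has no flux through $\xi=0$ (Definition~\ref{def:gen}). The flux condition is automatic for smooth and for conically singular flows.

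\begin{mtheorem}\label{thm:D}
Every admissible $P_0$ is the initial value of a unique generalised flow, and this flow exists for all $t\ge0$.

Suppose that $P_0$ changes sign $n<\infty$ times, and that the flow never equals $C_1$, as is automatic if $\ell\ne1$. Then one can remove at most $n$ times from $(0,\infty)$ so that, on each remaining interval, the flow either is smooth on $\LS$ throughout or has a Heisenberg point throughout.
\end{mtheorem}

\begin{mtheorem}\label{thm:E}
The generalised flow $\cE_\ell$ starting at $C_\ell$ is an expander. For $\ell>1$ it is the complete expander of \cite{HJN}, and for $\ell=1$ it is static. For $\ell<1$ it has a Heisenberg point and bounded torsion at each time $t>0$, with $P=-c_\ell t^2+O(\xi^6)$ for some $c_\ell>0$.
\end{mtheorem}

So the shrinker continues as $\cE_{1/2}$, and no invariant continuation keeps the singularity conical. Invariant surgery does not avoid this. If the vertex of $C_{1/2}$ is smoothed at scales tending to zero, the flow becomes singular again after times tending to zero (Lemma~\ref{lem:type}).

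\begin{mtheorem}\label{thm:F}
Consider the generalised flow from an admissible $P_0$ with asymptotic cone $C_\ell$.
\begin{enumerate}
\item Its parabolic blow-downs converge to $\cE_\ell$. For all large $t$ it is smooth if $\ell>1$ and has a Heisenberg point if $\ell<1$.
\item If $P_0$ is bounded, then $P(\cdot,t)$ converges to a constant $c$, that is, to a torsion-free structure. The constant is determined by the conserved quantity \eqref{eq:m}. If $c>0$, the flow is eventually smooth and converges to a Bryant--Salamon structure in $C^\infty_{\rm loc}(\LS)$. If $c<0$, it eventually has a Heisenberg point.
\item Let $\varphi_{\rm BS}$ be a Bryant--Salamon structure. Every \gtwo-structure $\varphi_{\rm BS}+d\beta$, with $\beta$ invariant and compactly supported, flows to $\varphi_{\rm BS}$. For suitable $\beta$ the flow is singular on an arbitrarily long interval of time.
\end{enumerate}
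\end{mtheorem}

For general AC initial data, short-time existence and uniqueness are due to Khan \cite{Kh}.

\subsection{Structure of the paper}\mbox{}

\smallskip\noindent\emph{Symmetry and self-similarity.}
As in work of Brendle \cite{Bre} and Chodosh \cite{Ch} on Ricci solitons, we regard an approximate symmetry as a solution of the linearised flow. In place of their maximum principles we use an energy inequality for 2-form potentials modulo gauge, proved in Section~\ref{s:lin}. It extends Hitchin's computation of the second variation of volume \cite{Hi} to structures with torsion. Its key feature is that only $|\tau|^2$ appears in it. Section~\ref{s:cones} shows that the relevant energy is $O(t^{9/2})$, whereas \eqref{eq:star} only allows it to grow like a smaller power of $t$. Hence it vanishes.

\smallskip\noindent\emph{Invariant flows.}
Section~\ref{s:inv} reduces the invariant flow to a scalar diffusion equation for $P$ and solves it. Section~\ref{s:tip} uses one family of barriers to decide what happens at $\xi=0$. The remaining results are deduced in Section~\ref{s:long}.

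\subsection{Further questions}\mbox{}

\smallskip\noindent\textbf{Question 1.} Does Theorem~\ref{thm:B} hold for non-invariant flows that violate \eqref{eq:star}?

\smallskip\noindent\textbf{Question 2.} Is Laplacian flow well-posed on compact spaces with Heisenberg points?

\section{An energy inequality for the linearised flow}\label{s:lin}

\subsection{Closed \gtwo-structures}

We recall some facts from \cite[\S\S2, 4, 6]{Br}. Write $\psi=*\varphi$. We have $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$, where $\Lambda^2_7=\{\iota_V\varphi\}$, and
\begin{equation}\label{eq:pair}
\beta\wedge\gamma\wedge\varphi=\bigl(2\langle\pi_7\beta,\pi_7\gamma\rangle-\langle\pi_{14}\beta,\pi_{14}\gamma\rangle\bigr)\vol .
\end{equation}
Each $\gamma\in\Lambda^2_{14}$ satisfies $\gamma\wedge\psi=0$, $\gamma\wedge\varphi=-{*\gamma}$ and $|\gamma\wedge\gamma|=|\gamma|^2$. If $\varphi$ is closed, then $d\psi=\tau\wedge\varphi$ with $\tau\in\Omega^2_{14}$. The derivatives of $\psi$ and $\tau$ in the direction of a closed 3-form $\eta$ satisfy
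\begin{equation}\label{eq:var}
D\psi(\eta)=*\bigl(\tfrac43\pi_1+\pi_7-\pi_{27}\bigr)\eta,\qquad
D\tau(\eta)\wedge\varphi=d\bigl(D\psi(\eta)\bigr)-\tau\wedge\eta .
\end{equation}
Diffeomorphism invariance, scaling and the flow equation give respectively
\begin{equation}\label{eq:nat}
D\tau(\Lie_V\varphi)=\Lie_V\tau,\qquad D\tau(3\varphi)=\tau,\qquad D\tau(d\tau)=\partial_t\tau .
\end{equation}

\begin{lemma}\label{lem:alg}
If $\beta,\gamma\in\Lambda^2_{14}$, then $|\pi_{27}(\beta\wedge\gamma)|^2\le\frac67|\beta|^2|\gamma|^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:pair}, $|\pi_1(\gamma\wedge\gamma)|^2=\frac17|\gamma|^4$. This gives the case $\beta=\gamma$. In general, normalise $|\beta|=|\gamma|=1$ and apply that case to both terms of $4\beta\wedge\gamma=(\beta+\gamma)^2-(\beta-\gamma)^2$, using $|\beta+\gamma|^2+|\beta-\gamma|^2=4$.
\end{proof}

\subsection{Potentials modulo gauge}

Let $\varphi(t)$ come out of a cone. On compact subintervals of $(0,T)$ the metrics are complete, uniformly equivalent and of bounded geometry, and all space and time derivatives of $\varphi$ are bounded. Write $H^\infty$ for the tensors all of whose derivatives lie in $L^2$.

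\begin{lemma}\label{lem:kill}
A Killing field $V$ of $(M,\varphi(t))$ or of $(C,\varphi_C)$ that is square-integrable near infinity vanishes.
\end{lemma}

\begin{proof}
Since $\nabla^*\nabla V=\mathrm{Ric}(V)$, local elliptic estimates give $|V|\to0$ at infinity. We have $|E|\asymp r$ and $\Lie_Eg=2g+O(r^{-2})$. So along a unit-speed geodesic $c$, the function $\langle E,\dot c\rangle$ has derivative at least $\frac12$ while $r$ is large. Hence a geodesic that starts sufficiently far out with $\langle E,\dot c\rangle>\frac12|E|$ stays far out and tends to infinity. Along it $\langle V,\dot c\rangle$ is constant, and therefore zero. These initial directions form an open set, so $V$ vanishes far out, and hence everywhere.
\end{proof}

Let $\cZ$ be the $L^2$-closure of the compactly supported smooth closed 2-forms. It does not depend on $t$.

\begin{lemma}\label{lem:coercive}
At each time, $\pi_{14}\colon\cZ\to L^2$ is bounded below.
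\end{lemma}

\begin{proof}
If $\kappa=d\alpha$ with $\alpha$ compactly supported, then $\int\kappa\wedge\kappa\wedge\varphi=0$, so $\|\pi_{14}\kappa\|^2=2\|\pi_7\kappa\|^2$. The closure of these forms has finite codimension in $\cZ$, because $H^2_c(M)$ is finite-dimensional. It therefore suffices to prove injectivity. If $\kappa=\iota_V\varphi\in\cZ$, then $\Lie_V\varphi=0$ weakly. So $V$ is a smooth $L^2$ Killing field, and $V=0$.
\end{proof}

A \emph{linearised solution} is a smooth family of 2-forms $\beta(t)\in H^\infty$, $0<t<T$, such that
\begin{equation}\label{eq:linsol}
\partial_t\beta=D\tau(d\beta)+\iota_W\varphi+d\alpha,
\end{equation}
where the vector field $W(t)$ and the 1-form $\alpha(t)$ have compact support. Its \emph{energy} is
\[
N(t)=\min_{\kappa\in\cZ}\|\pi_{14}(\beta(t)+\kappa)\|^2_{L^2(\varphi(t))}.
\]
This is the minimum of a coercive quadratic functional that depends smoothly on $t$. Hence the minimiser $\kappa(t)$ is unique and depends smoothly on $t$ in $L^2$, and $N$ is smooth.

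The minimiser satisfies $d\kappa=0$ and $d^*\pi_{14}(\beta+\kappa)=0$. This system has injective symbol. Indeed, an element of the kernel of the symbol at a covector $\zeta\neq0$ has the form $\zeta\wedge a$ with $\iota_\zeta\pi_{14}(\zeta\wedge a)=0$. Pairing with $a$ gives $\pi_{14}(\zeta\wedge a)=0$, and then $\zeta\wedge a=0$ by \eqref{eq:pair}. Thus $\kappa\in H^\infty$, and there is a vector field $V\in H^\infty$ with
\begin{equation}\label{eq:gauge}
\gamma:=\beta+\kappa+\iota_V\varphi\in\Omega^2_{14},\qquad d^*\gamma=0,\qquad N=\|\gamma\|^2 .
\end{equation}

\begin{prop}\label{prop:energy}
The energy of every linearised solution satisfies
\[
\frac{dN}{dt}\le\frac{12}{7}\,\sup_M|\tau|^2\,N .
\]
\end{prop}

\begin{proof}
Fix $t_0$, and let $\kappa$, $V$, $\gamma$ be as in \eqref{eq:gauge} at that time. Extend $\gamma$ to nearby times by
\[
\gamma(t)=\beta(t)+\kappa+\iota_V\varphi(t)+(t-t_0)\,d\bigl(\iota_V\tau(t_0)-\alpha(t_0)\bigr).
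\]
The last term lies in $\cZ$, so \eqref{eq:pair} gives
\[
N(t)\le\|\pi_{14}\gamma(t)\|^2=-\int\gamma(t)^2\wedge\varphi(t)+2\|\pi_7\gamma(t)\|^2,
\]
with equality at $t_0$. The term $\|\pi_7\gamma(t)\|^2$ is $O((t-t_0)^2)$. Hence at $t_0$
\[
N'=-2\int\gamma\wedge\dot\gamma\wedge\varphi-\int\gamma^2\wedge d\tau .
\]
Put $\eta=d\gamma$. By \eqref{eq:linsol} and \eqref{eq:nat},
\[
\dot\gamma=D\tau(d\beta)+\Lie_V\tau+\iota_W\varphi=D\tau(\eta)+\iota_W\varphi .
\]
The term $\iota_W\varphi$ does not contribute, by \eqref{eq:pair}. Substituting \eqref{eq:var} and integrating by parts in both integrals gives
\begin{equation}\label{eq:identity}
N'=2\int\eta\wedge D\psi(\eta)+4\int\tau\wedge\gamma\wedge\eta .
\end{equation}
Now $\eta\wedge\varphi=-d{*\gamma}=0$, so $\pi_7\eta=0$. Differentiating $\gamma\wedge\psi=0$ gives $\pi_1\eta=\frac c7\varphi$, where $c=\langle\tau,\gamma\rangle$. The integrand in \eqref{eq:identity} is therefore
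\[
\tfrac8{21}c^2-2|\pi_{27}\eta|^2-\tfrac47c^2+4\langle *(\tau\wedge\gamma),\pi_{27}\eta\rangle
\le2|\pi_{27}(\tau\wedge\gamma)|^2 .
\]
By Lemma~\ref{lem:alg} this is at most $\frac{12}7|\tau|^2|\gamma|^2$.
\end{proof}

\section{Symmetry and self-similarity of flows out of cones}\label{s:cones}

In this section we prove Theorem~\ref{thm:A}. We first show that outside the core the symmetries of the cone persist to infinite order.

\begin{lemma}\label{lem:flat}
Let $b$ be either $\Lie_KB$ or $(2t\partial_t+\Lie_E-3)B$. On $\{r^2\ge\Lambda t\}$ we have, for all $j,k,n\geq0$,
\[
|\nabla^kB|\le C_kr^{1-k},\qquad|\nabla^k\partial_t^jb|\le C_{jkn}\,r^{1-k-2j}(t/r^2)^n .
\]
\end{lemma}

\begin{proof}
Both \eqref{eq:out} and the claim are invariant under parabolic rescaling, so we may assume $1\le r\le2$. There all spatial derivatives of $\varphi$ are bounded. By the flow equation, each $\partial_t^j\tau$ is a natural differential expression in $\varphi$. So $B$ is smooth up to $t=0$, with uniform bounds, and its Taylor coefficients $B^{(j)}=\partial_t^jB|_{t=0}$ are natural expressions in $\varphi_C$ and $E$. Naturality and scaling give $\Lie_KB^{(j)}=0$ and $\Lie_EB^{(j)}=(3-2j)B^{(j)}$. Hence the Taylor series of $b$ at $t=0$ vanishes, and the claim follows from Taylor's theorem.
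\end{proof}

Fix a smooth function $\chi$ of $r/\sqrt t$ that vanishes for $r^2\le\Lambda t$ and equals $1$ for $r^2\ge4\Lambda t$. Extend it by zero to $M$.

\begin{proof}[Proof of Theorem~\ref{thm:A}\textup{(i)}]
Put $Y=\chi K$ and
\[
\beta=\iota_Y\varphi+d(\chi\,\iota_KB)=\chi\,\Lie_KB+d\chi\wedge\iota_KB .
\]
Then $d\beta=\Lie_Y\varphi$. Since $\partial_tB=\tau$, we also have
\[
\partial_t\beta=\Lie_Y\tau+\iota_{\dot Y}\varphi+d(\dot\chi\,\iota_KB).
\]
By \eqref{eq:nat} and Lemma~\ref{lem:flat}, $\beta$ is a linearised solution. It vanishes on the core, and elsewhere $|\beta|\le C_n\,r(t/r^2)^n$ for every $n$. Thus
\[
N(t)\le\|\beta(t)\|^2=O(t^{9/2}).
\]
By \eqref{eq:star} and Proposition~\ref{prop:energy}, there is $\theta<\frac{12}7\cdot\frac{21}8=\frac92$ such that $t^{-\theta}N(t)$ is nonincreasing for small $t$. This function tends to $0$ as $t\to0$. So $N$ vanishes for small $t$, and then for all $t$ by Gr\"onwall's inequality.

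Differentiating \eqref{eq:gauge} shows that $\tilde K(t)=Y+V$ preserves $\varphi(t)$, and hence also $\tau(t)$. Therefore
\[
\Lie_{\partial_t\tilde K}\varphi=-\Lie_{\tilde K}d\tau=0 .
\]
As $\partial_t\tilde K\in L^2$, Lemma~\ref{lem:kill} shows that $\tilde K$ is independent of $t$. Letting $t\to0$, we see that $\tilde K-K$ is a Killing field of the cone. It is square-integrable near infinity, so $\tilde K=K$ on $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}\textup{(ii)}]
Put $Y=\chi E$ and $\hat B_j(t)=B_j+\int_{t_j}^t\tau$. The form $\hat B_j(t)$ is a primitive of $\varphi(t)$ on $M$ and equals $B(t)$ on $\{r^2\ge\Lambda t_j\}$. Set
\[
\beta_j=2t\tau-3\hat B_j+\iota_Y\varphi+d(\chi\,\iota_EB).
\]
Outside a compact set this equals $(2t\partial_t+\Lie_E-3)B$. By \eqref{eq:nat},
\[
\partial_t(2t\tau-3\hat B_j)=2t\,D\tau(d\tau)-\tau=D\tau(2t\,d\tau-3\varphi).
\]
The other terms are treated as in (i), so $\beta_j$ is a linearised solution. The forms $\beta_j$ differ from one another by compactly supported closed forms, so they all have the same energy $N$. The small core condition, \eqref{eq:star} and Lemma~\ref{lem:flat} give
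\[
N(t_j)\le\|\beta_j(t_j)\|^2=O(t_j^{9/2}).
\]
As before, $N\equiv0$. Hence $\eta:=2t\,d\tau-3\varphi+\Lie_{\tilde E}\varphi$ vanishes for $\tilde E=Y+V$. By \eqref{eq:nat},
\[
\partial_t\eta=d\,D\tau(\eta)+\Lie_{\partial_t\tilde E}\varphi .
\]
So Lemma~\ref{lem:kill} shows that $\tilde E$ is independent of $t$. Letting $t\to0$ gives $\Lie_{\tilde E}\varphi_C=3\varphi_C$, and the same lemma gives $\tilde E=E$ on $C$.
\end{proof}

\section{The \Sp-invariant flow}\label{s:inv}

\subsection{Reduction to a scalar equation}

We use the set-up of \cite[\S2.2]{HJN}. After a discrete normalisation, an invariant closed \gtwo-structure on $I\times\CP^3$ is
\[
\varphi=(x^2\omega_1+y^2\omega_2)\wedge ds+xy^2\,d\omega_2,\qquad(xy^2)'=\tfrac12x^2+y^2 .
\]
Here $\omega_1,\omega_2$ are invariant 2-forms with $d\omega_2=2\,d\omega_1$, and a prime denotes $d/ds$. The torsion is $\tau=\tau_1\omega_1+\tau_2\omega_2$, where
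\[
\tau_2=(y^2)'-x,\qquad\tau_1=-2x^2\tau_2/y^2,\qquad|\tau|^2=6\tau_2^2/y^4 .
\]
A complete invariant closed \gtwo-structure with principal orbit $\CP^3$ is defined on $\LS$.

With $\xi$ and $P$ as in the introduction, and $L=y^2/x^2$, put
\[
z=\xi^{-4/3}P=\frac{L-1}{L^{1/3}},\qquad p=\frac{y^2}{\xi'}=\frac{2L}{2L+1},\qquad u=\int_0^\xi p\,d\xi .
\]
Then $p=\Pi(z)$ for an analytic increasing diffeomorphism $\Pi\colon\R\to(0,1)$, with
\[
\Pi'=\frac{6L^{4/3}}{(2L+1)^3}.
\]
The 3-form is
\begin{equation}\label{eq:phi}
\varphi=d\bigl(2(\xi-u)\,\omega_1+u\,\omega_2\bigr).
\end{equation}
Differentiating $P=y^4-\xi^2/y^2$ gives $P'=(2y^2+x^2)\tau_2$, that is, $P_\xi=2\tau_2$.

Under Laplacian flow, at a fixed point of the manifold, $\partial_t\xi=\tau_2+\frac12\tau_1$ and $\partial_t(du)=d\tau_2$. Holding $\xi$ fixed instead, we obtain $p_t=J_\xi$, where
\begin{equation}\label{eq:J}
J=\tau_2-p\,(\tau_2+\tfrac12\tau_1)=\tfrac32(1-p)P_\xi .
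\end{equation}
Equivalently,
\begin{equation}\label{eq:P}
P_t=\cF(P):=\frac{3\,\xi^{4/3}}{2\,\Pi'(z)}\bigl((1-p)P_\xi\bigr)_\xi .
\end{equation}
Conversely, any solution of \eqref{eq:P} gives $\partial_t\varphi=d\tau-\Lie_Z\varphi$ with $Z=(\tau_2+\frac12\tau_1)\partial_\xi$.

Equation \eqref{eq:P} is uniformly parabolic wherever $P$ and $\log\xi$ are bounded, and it is at most quadratic in $P_\xi$. It is invariant under the rescaling
\[
P_\mu(\xi,t)=\mu^{-4}P(\mu^3\xi,\mu^2t).
\]
In terms of $k=x^2y^2$ we also have
\begin{equation}\label{eq:k}
P=\frac{\xi^4}{k^2}-k,\qquad p=\frac{2\xi^4}{2\xi^4+k^3},\qquad J=-\frac32k_\xi+\frac{3kp}{\xi}.
\end{equation}

\begin{definition}\label{def:gen}
A \emph{generalised flow} is a continuous function $P$ on $\R_{>0}\times[0,T)$, smooth for $t>0$, such that $u_t=J$, and such that $z$ tends to a constant $z_\infty$ as $\xi\to\infty$, uniformly on compact time intervals.
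\end{definition}

The equation $u_t=J$ follows from \eqref{eq:P} whenever $J\to0$ as $\xi\to0$, locally uniformly in $t$. Since $|J|\le2y^2|\tau|$, this holds for smooth flows on $\LS$. It also holds at a conical singularity, where $y=O(s)$ and $|\tau|=O(s^{-1})$.

\subsection{Comparison, existence and uniqueness}

Given a function $Q$ in place of $P$, define $p$, $u$ and $J$ by the same formulae. Call $Q$ a \emph{subsolution} if $u_t-J$ is nonpositive and nonincreasing in $\xi$. Call it a \emph{supersolution} if $u_t-J$ is nonnegative and nondecreasing in $\xi$. The next lemma needs no information about $Q$ at $\xi=0$.

\begin{lemma}\label{lem:comp}
Let $Q$ be a subsolution and $\bar Q$ a supersolution on $(0,\delta]\times[t_0,t_1]$. If $Q\le\bar Q$ at $t=t_0$ and at $\xi=\delta$, then $Q\le\bar Q$ everywhere.
\end{lemma}

\begin{proof}
The function $w=u-\bar u$ extends continuously by $w(0,t)=0$. We must show that it is nonincreasing in $\xi$. If it is not, then for small $\varepsilon>0$ the function
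\[
w(\xi_2,t)-w(\xi_1,t)-\varepsilon(t-t_0),\qquad0\le\xi_1\le\xi_2\le\delta,
\]
has a positive maximum. At that maximum $\xi_1<\xi_2$ and $t>t_0$.

At $\xi_2$ we have $w_\xi=0$ and $w_{\xi\xi}\le0$. This is true even if $\xi_2=\delta$, because $w_\xi\le0$ there. Thus $Q=\bar Q$ and $J\le\bar J$ at $\xi_2$. Likewise $J\ge\bar J$ at $\xi_1$ if $\xi_1>0$. Whether or not $\xi_1=0$, the definition of sub- and supersolutions now gives $w_t(\xi_2,t)-w_t(\xi_1,t)\le0$. But at the maximum this quantity is at least $\varepsilon$.
\end{proof}

\begin{prop}\label{prop:exist}
Let $P_0$ be admissible, with $|P_0|\le A(1+\xi^{4/3})$. There is a unique generalised flow with initial value $P_0$. It exists for all time and satisfies
\begin{equation}\label{eq:crude}
|P|\le C(A)\,(1+t^2+\xi^{4/3}).
\end{equation}
If admissible data with a common constant $A$ converge locally uniformly to $P_0$, then their flows converge in $C^\infty_{\rm loc}(\R_{>0}^2)$ to that of $P_0$.
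\end{prop}

\begin{proof}
\emph{Existence.} Solve \eqref{eq:P} on $[1/n,n]$ with Neumann conditions. As initial data take smooth approximations of $P_0$ that are constant near the endpoints and bounded by $2A(1+\xi^{4/3})$.

Choose a smooth nondecreasing function $h\ge1+\xi^{4/3}$ that equals $2$ on $[0,1]$ and $2\xi^{4/3}$ for large $\xi$. Consider $Q=\pm2A(1+A't)h$ for $t\le1/A'$. Then $\cF(Q)=0$ for $\xi\le1$, and $|\cF(Q)|\le C(A)\xi^{2/3}$ for $\xi\ge1$. So for $A'$ large, depending only on $A$, these functions are upper and lower barriers for the Neumann problems. They also bound the rescalings $P_\mu$ for all $\mu\ge1$, and this gives \eqref{eq:crude}.

By the theory of quasilinear parabolic equations \cite[Chapter V]{LSU}, the approximate solutions exist for all time and obey uniform interior estimates. A subsequence therefore converges. The approximations satisfy $\partial_t\int_{1/n}^\xi p=J$, so the limit satisfies $u_t=J$.

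The local barriers $P_0(\xi_0)\pm(\varepsilon+A_1(\xi-\xi_0)^2+A_2t)$ show that the initial value is attained continuously. The modulus of continuity depends only on a local bound for $P$ and on the modulus of continuity of $P_0$. Apply this to $P_\mu$ near $\xi=1$ as $\mu\to\infty$. It shows that $z\to z_\infty$ uniformly on compact time intervals.

\emph{Uniqueness.} Let $P^\pm$ be flows constructed in this way from $P_0\pm\varepsilon\xi^{4/3}$. By Lemma~\ref{lem:comp} with $\delta$ large, every generalised flow from $P_0$ lies between them. Choose a smooth function $\zeta>0$ equal to $1$ on $(0,1]$ and to $\xi^{-2}$ for large $\xi$. Put
\[
I(t)=\int_0^\infty(p^+-p^-)\,\zeta=-\int_0^\infty(u^+-u^-)\,\zeta_\xi .
\]
By \eqref{eq:k},
\[
I'=-\int_1^\infty\Bigl(\tfrac32(k^+-k^-)\,\zeta_{\xi\xi}+3(k^+p^+-k^-p^-)\,\frac{\zeta_\xi}{\xi}\Bigr).
\]
For $\xi\ge1$ and bounded $t$, the functions $z^\pm$ are bounded. Both differences in the integrand are then at most $C\xi^{4/3}(p^+-p^-)$ in absolute value. So $I'\le CI$, with $C$ independent of $\varepsilon\le1$. Since $I(0)=O(\varepsilon)$, uniqueness follows.

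\emph{Continuity.} By the argument for existence, any subsequence of the flows has a further subsequence converging to a generalised flow from $P_0$. Now apply uniqueness.
\end{proof}

\section{Behaviour at the singular orbit}\label{s:tip}

\subsection{Smooth points and Heisenberg points}

\begin{prop}\label{prop:tip}
Let $P$ be a bounded solution of \eqref{eq:P} on $(0,\delta]\times(t_0,t_1)$, and let $c>0$.
\begin{enumerate}
\item If $P\ge c$, then $\varphi$ and $Z$ extend smoothly over the zero section of $\LS$, and $\varphi$ is positive there. Interior estimates depend only on the bounds for $P$.
\item If $P\le-c$, then the metric completion at $\xi=0$ is a single point. At distance $s$ from it, $x\asymp s^{-1/3}$ and $y\asymp s^{1/3}$, and the ball of radius $s$ has volume $\asymp s^{5/3}$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put $f=y^{-2}=k/\xi^2$. Since $P=f^{-2}-\xi^2f$, the function $f$ lies between two positive constants. Regard it as a radial function of $v\in\R^3$, with $|v|=\xi$, and set
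\[
\varrho=\frac{2(1-p)}{\xi^2}=\frac{2f^3}{2+|v|^2f^3}.
\]
By \eqref{eq:k}, the equation $p_t=J_\xi$ becomes
\[
\varrho_t=3\Delta f+3\operatorname{div}(f\varrho\,v).
\]
Here $f$ is a smooth function of $(v,\varrho)$ with $\partial f/\partial\varrho>0$. So this is a uniformly parabolic equation for $\varrho$ in divergence form, with smooth coefficients.

There are functions cutting out the origin of $\R^3$ whose Dirichlet energies tend to zero. Using them in Caccioppoli's inequality shows that the bounded function $\varrho$ has gradient in $L^2_{\rm loc}$ and is a weak solution across $v=0$. It is therefore smooth, by the De Giorgi--Nash and Schauder estimates \cite{LSU}.

Take $\xi$ as the fibre radius of $\LS$. Then $\xi\omega_2$ and $\xi^3\omega_1$ are smooth forms, and \eqref{eq:phi} reads
\[
\varphi=d(\xi\omega_2)+d\bigl(a\,\xi^3(\omega_1-\tfrac12\omega_2)\bigr),\qquad a(v)=\int_0^1\varrho(qv)\,q^2\,dq .
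\]
This is smooth. Along the zero section it agrees with the Bryant--Salamon form having the same value of $P(0)$, so it is positive. The field $Z=\frac12P_\xi(1-\xi^2f^3)\partial_\xi$ is also smooth.

(ii) By \eqref{eq:k}, $k$ lies between two positive constants. Hence $x=k/\xi\asymp\xi^{-1}$ and $y\asymp\xi$, so $ds\asymp\xi^2d\xi$ and $s\asymp\xi^3$. The orbits have volume proportional to $\xi^2$. The horizontal distribution of $\CP^3$ is bracket generating, so any two points of an orbit are joined by a horizontal path of length $O(y)$. Thus the orbits shrink to a point, and the claims follow.
\end{proof}

\subsection{Barriers}

\begin{lemma}\label{lem:barrier}
Let $P$ be a generalised flow and let $\sigma=\pm1$.
\begin{enumerate}
\item Suppose $\sigma P>0$ on $(0,\delta]\times[t_0,t_1]$. Then for every $t_2>t_0$, the function $\sigma P$ has a positive lower bound on $(0,\delta]\times[t_2,t_1]$.
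\item Given $A,b>0$, there are $T,\kappa>0$ with the following property. If $\sigma P\ge-A$ on $(0,1]$ at time $t_0$, and $\sigma P(1,t)\ge b$ for $t\in[t_0,t_1]$, then $\sigma P\ge\kappa$ on $(0,1]\times[t_0+T,t_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $Q=\sigma(\kappa\xi^{11/6}+c(t))$ with $\kappa>0$. For this function $\xi z_\xi=-\frac43z+\frac{11}6\sigma\kappa\xi^{1/2}$, so
\[
\sigma\cF(Q)=\tfrac{11}4\kappa\,\xi^{7/6}\bigl(\Gamma-\tfrac{11}6\sigma\kappa\xi^{1/2}\bigr),\qquad
\Gamma=\frac{5(1-\Pi)}{6\,\Pi'}+\frac43z=\frac{68L^2-28L+5}{36L^{4/3}} .
\]
The numerator of $\Gamma$ has no real root. Comparing with $z$ as $L\to0$ and as $L\to\infty$ shows that $\Gamma/(1+|z|)$ has a positive lower bound. Hence there are absolute constants $a,\kappa_0>0$ such that, for $\xi\le1$ and $\kappa\le\kappa_0$,
\begin{equation}\label{eq:bar}
\sigma\cF(Q)\ge a\kappa\bigl(\xi^{7/6}+|c|\,\xi^{-1/6}\bigr)\ge a\kappa|c|^{7/8}.
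\end{equation}
Suppose that $c$ is $C^1$ and
\begin{equation}\label{eq:c}
0\le\dot c\le a\kappa|c|^{7/8}.
\end{equation}
Then $Q$ satisfies $0\le\sigma p_t\le\sigma J_\xi$ and $J=O(\xi^{5/6})$. This justifies the formula $u_t-J=\int_0^\xi(p_t-J_\xi)$. So $Q$ is a subsolution if $\sigma=1$ and a supersolution if $\sigma=-1$. Since $\frac78<1$, a solution of \eqref{eq:c} can rise from any negative value to $0$ in finite time, leave $0$ at once, reach $\kappa$ in finite time, and stay there.

For (ii), take $\kappa=\min(\kappa_0,b/2)$ and such a function $c$ with $c(t_0)=-A-\kappa$, and apply Lemma~\ref{lem:comp}.

For (i), assume $\delta\le1$. Choose $t'\in(t_0,t_2)$, and let $\rho>0$ solve $\dot\rho=-\frac{6a}{11}\rho^{1/3}$ on $[t_0,t')$ with $\rho(t')=0$. Take $t'$ so close to $t_0$ that $\rho(t_0)<\delta$. Then choose $\kappa\le\kappa_0$ with $\sigma P\ge2\kappa$ on $[\rho(t_0),\delta]\times\{t_0\}$ and on $\{\delta\}\times[t_0,t_1]$.

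For $c=-\kappa\rho^{11/6}$ we have $\dot c=a\kappa\rho^{7/6}$. By \eqref{eq:bar}, $\sigma Q_t\le\sigma\cF(Q)$ on the region $\{\rho(t)\le\xi\le\delta\}$, and $Q$ vanishes on its inner boundary. The classical maximum principle gives $\sigma P\ge\sigma Q$ on this region. Hence $\sigma P(\xi,t')\ge\kappa\xi^{11/6}$ on $(0,\delta]$. From time $t'$ on, apply Lemma~\ref{lem:comp} with a solution of \eqref{eq:c} that has $c(t')=0$ and $0<c\le\kappa$ afterwards.
\end{proof}

\subsection{Finitely many transitions}

We use Sturm's theorem in the form proved by Angenent \cite{An}. For a nonzero solution of a linear parabolic equation on a compact interval, with Neumann conditions or nonvanishing boundary values, the number of zeros is finite at positive times and nonincreasing. It drops strictly across any time at which there is a multiple zero. The number of sign changes is also nonincreasing. This applies to $P$, because \eqref{eq:P} has no term of order zero.

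\begin{proof}[Proof of Theorem~\ref{thm:D}]
Existence and uniqueness were proved in Proposition~\ref{prop:exist}. Let $n(t)$ be the number of sign changes of $P(\cdot,t)$. The approximating data in that proposition can be chosen with at most $n$ sign changes, so $n(t)\le n$. By uniqueness we may restart the construction at any time. Hence $n(t)$ is nonincreasing, and it jumps at most $n$ times.

Consider an open interval on which $n(t)$ is constant. Each $P(\cdot,t)$ is analytic \cite{Fr} and not identically zero, so its zeros are isolated. They are also simple. Otherwise Sturm's theorem on a small rectangle around a multiple zero would give more sign changes at a slightly earlier time.

So there are exactly $n(t)$ zeros, and they depend continuously on $t$. It follows that $P$ has one fixed sign between $\xi=0$ and its first zero, or everywhere if it has no zero. Lemma~\ref{lem:barrier}(i), \eqref{eq:crude} and Proposition~\ref{prop:tip} complete the proof.
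\end{proof}

\section{Expanders and long-time behaviour}\label{s:long}

\subsection{Flows out of the invariant cones}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
The cone $C_\ell$ is $P_0=z_\infty\xi^{4/3}$, where $z_\infty$ has the sign of $\ell-1$. It is fixed by rescaling, so uniqueness gives
\[
P=t^2\Phi(\xi t^{-3/2})
\]
for some function $\Phi$. This is an expander, and it is static if $\ell=1$. Otherwise, Lemma~\ref{lem:comp} and the strong maximum principle show that $P$ has the sign $\sigma$ of $\ell-1$ everywhere. Lemma~\ref{lem:barrier}(i) then gives
\begin{equation}\label{eq:Phi}
\inf_{(0,1]}\sigma\Phi>0 .
\end{equation}
If $\ell>1$, the expander is smooth and complete by Proposition~\ref{prop:tip}, so it is the one in \cite{HJN}.

If $\ell<1$, it has a Heisenberg point, and $p=O(\xi^4)$ by \eqref{eq:k}. At $t=1$, self-similarity gives $J=u_t=\frac32(u-\xi p)=O(\xi^5)$. Hence $P_\xi=O(\xi^5)$, which gives the stated expansion and $|\tau|=O(\xi^3)$. At infinity $|\tau|=O(s^{-1})$, by self-similarity and interior regularity up to $t=0$.
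\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that \eqref{eq:star} holds. By Theorem~\ref{thm:A}(i), the generators of the \Sp-action extend to Killing fields on $M$ that preserve every $\varphi(t)$. These fields are complete, and they satisfy the same bracket relations by unique continuation. Since \Sp{} is simply connected, the action extends to $M$.

In either case, then, the flow is invariant and complete with principal orbit $\CP^3$, so $M=\LS$. By \eqref{eq:out} it defines a generalised flow with initial value $C_\ell$, which must be $\cE_\ell$. Smoothness requires $P(0,t)=y^4>0$, whereas $P\le0$ on $\cE_\ell$ for $\ell\le1$. Hence $\ell>1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Rescale parabolically at scales $\rho_j\to0$, with base points on $\{r=2\rho_j\}$. On compact subintervals of $(0,\infty)$ the rescaled flows have uniformly bounded $|\mathrm{Rm}|+|\nabla\tau|$. By \eqref{eq:out}, their injectivity radii at the base points are bounded below at time $1/\Lambda$. These are the hypotheses of the compactness theorem of Lotay--Wei \cite{LW}. So a subsequence converges to a complete Laplacian flow for $t\in(0,\infty)$, and this limit satisfies \eqref{eq:star}.

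On any compact subset of $C_\ell$, at a small enough fixed time, \eqref{eq:out} controls the rescaled metrics with all derivatives. The embeddings of these subsets therefore subconverge to a time-independent embedding of $C_\ell$ in the limit, and \eqref{eq:out} holds there with no error term. By the diameter bound, each $\{r=\rho\}$ bounds a compact domain in the limit. The union of this domain with $\{r\ge\rho\}$ is open and complete, so it is the whole limit manifold. Thus the limit comes out of $C_\ell$, and Theorem~\ref{thm:B} applies.
\end{proof}

\begin{remark}\label{rmk:bound}
The complete invariant expanders satisfy the hypotheses of Theorem~\ref{thm:A}(i). Estimate \eqref{eq:out} follows from interior regularity up to $t=0$ and scaling, after integrating the vector field $Z$. For \eqref{eq:star}, it is shown in \cite[\S\S2.4, 3.3]{HJN} that away from the zero section
\[
0<3\tau_2<\lambda xy^2,\qquad\tfrac32x\tau_2<y^2-x^2 .
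\]
Multiplying these gives $\frac92\tau_2^2<\lambda y^4$. Hence $|\tau|^2\le\frac43\lambda=2/t$. The shrinker has $x=s$ and $y^2=\frac32|t|+\frac14s^2$, so $\tau_2=-\frac s2$ and $|\tau|^2=3s^2/(2y^4)\le1/|t|$.
\end{remark}

\subsection{Convergence}

\begin{lemma}\label{lem:type}
Let admissible data with a common constant $A$ converge locally uniformly to $C_\ell$, where $\ell\ne1$, and let $\sigma$ be the sign of $\ell-1$. Fix $t_*>0$. Then for large $j$, the flows $P^j$ satisfy a uniform positive lower bound on $\sigma P^j$ in a fixed neighbourhood of $(\xi,t)=(0,t_*)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Phi}, $\cE_\ell$ satisfies $\sigma P(1,t)\ge2b$ for all $t\ge1$ and some $b>0$. For any fixed $\mu>0$, the rescalings $P^j_\mu$ converge to $\cE_\ell$ by Proposition~\ref{prop:exist}. We want to apply Lemma~\ref{lem:barrier}(ii) to them with $\mu$ small, so we need to know how the waiting time $T$ depends on $\mu$.

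By \eqref{eq:crude}, $|P^j_\mu(\cdot,1)|\le C\mu^{-4}$ on $(0,1]$ for $\mu\le1$. In the proof of Lemma~\ref{lem:barrier}, the first inequality of \eqref{eq:bar} shows that we may replace $|c|^{7/8}$ in \eqref{eq:c} by $\max(|c|,|c|^{7/8})$. So we can take $T=O(1+|\log\mu|)$. Fix $\mu$ so small that $t_*/\mu^2>T+2$. For large $j$ we have $\sigma P^j_\mu(1,t)\ge b$ on $[1,t_*/\mu^2+1]$, and Lemma~\ref{lem:barrier}(ii) gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:F}]
(i) As $\mu\to\infty$, the initial values of $P_\mu$ converge to $C_\ell$ with a common constant $A$. Apply Proposition~\ref{prop:exist}, Lemma~\ref{lem:type} and Proposition~\ref{prop:tip}.

(ii) Constants solve the Neumann problems in Proposition~\ref{prop:exist}, so $|P|\le A:=\sup|P_0|$. Thus $p-\frac23=O(\xi^{-4/3})$ uniformly in $t$, and the quantity
\begin{equation}\label{eq:m}
m=\int_0^\infty\bigl(p-\tfrac23\bigr)\,d\xi=\lim_{\xi\to\infty}\bigl(u-\tfrac23\xi\bigr)
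\end{equation}
is finite. To see that it is conserved, set $G(\xi,P)=\frac32\int_0^P(1-\Pi(q\xi^{-4/3}))\,dq$. Then $G$ is bounded along the flow, and $J=\frac{d}{d\xi}G+O(\xi^{-7/3})$. So the average of $u_t=J$ over $[R,2R]$ tends to $0$ as $R\to\infty$, uniformly in $t$.

Write $p_c$, $u_c$ and $m(c)$ for the quantities belonging to the static solution $P\equiv c$. The function $m(c)$ is strictly increasing and positively homogeneous of degree $\frac34$. So there is a unique $c_\infty$ with $m(c_\infty)=m$.

Let $\Omega$ be the set of limits of $u(\cdot,t_j+\cdot)$ as $t_j\to\infty$. By interior estimates it is a nonempty compact family of solutions on $\R_{>0}\times\R$, invariant under time translation. Fix $\varepsilon>0$ and consider
\[
U_c=u_c-m(c)+m+\varepsilon=\tfrac23\xi+m+\varepsilon-\int_\xi^\infty\bigl(p_c-\tfrac23\bigr).
\]
These are static solutions of the parabolic equation $u_t=J$, and they decrease with $c$. Every element of $\Omega$ lies below $U_{-A}$. Let $c^*$ be the largest $c$ such that every element of $\Omega$ lies below $U_c$. Evaluating at $\xi=0$ shows that $m(c^*)\le m+\varepsilon$.

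Suppose this inequality were strict. Then for $c$ near $c^*$, the function $U_c$ would exceed all elements of $\Omega$ by a definite amount near $\xi=0$ and near $\xi=\infty$. By maximality and compactness, some element of $\Omega$ would then touch $U_{c^*}$ at an interior point. This contradicts the strong maximum principle. Hence $m(c^*)=m+\varepsilon$ and $U_{c^*}=u_{c^*}$.

Letting $\varepsilon\to0$, and arguing in the same way from below, we get $\Omega=\{u_{c_\infty}\}$. So $P\to c_\infty$ in $C^\infty_{\rm loc}(\R_{>0})$. If $c_\infty\ne0$, Lemma~\ref{lem:barrier}(ii) keeps $P$ uniformly away from zero on $(0,1]$ for all large $t$. Proposition~\ref{prop:tip} gives the remaining claims.

(iii) Scale so that $\varphi_{\rm BS}$ is $P\equiv1$. By \eqref{eq:phi}, adding $d\beta$ changes neither $P$ near infinity nor $m$. So convergence follows from (ii).

For the last claim, choose a smooth function $P_*$ with $|P_*|\le1$, equal to $1$ near $0$ and to $-1$ for $\xi\ge\delta$. If $\delta$ is small, then $P_*$ has $m<0$. Let $h_1$ increase smoothly from $0$ on $[0,1]$ to $2$ on $[2,\infty)$, and let $h_2\ge0$ be a nonzero bump function supported in $(1,2)$. Put
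\[
P_0=P_*+h_1(\xi/R)+\theta R^{1/2}h_2(\xi/R),\qquad0\le\theta\le1 .
\]
For large $R$, the value of $m$ is negative at $\theta=0$, and positive of order $R^{1/6}$ at $\theta=1$. Choose $\theta$ so that $m=m(1)$. Then $u=u_1$ outside a compact subset of $\R_{>0}$, so the structure has the form $\varphi_{\rm BS}+d\beta$.

By (ii), the flow from $P_*$ satisfies $P(1,t)\le-2b<0$ for all $t\ge t_0$, for some $b$ and $t_0$. As $R\to\infty$, the data $P_0$ converge to $P_*$ with a common constant $A$. Given $t_1$, the flow from $P_0$ therefore satisfies $P(1,t)\le-b$ on $[t_0,t_1]$ once $R$ is large. By \eqref{eq:crude} and Lemma~\ref{lem:barrier}(ii), it has a Heisenberg point throughout $[t_0+T,t_1]$, where $T$ is independent of $R$ and $t_1$.
\end{proof}

\begin{thebibliography}{GLPS}

\bibitem[An]{An} S.~Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. \textbf{390} (1988), 79--96.

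\bibitem[Bre]{Bre} S.~Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. \textbf{194} (2013), 731--764.

\bibitem[Br]{Br} R.~Bryant, \emph{Some remarks on \gtwo-structures}, Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109.

\bibitem[BS]{BS} R.~Bryant and S.~Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. \textbf{58} (1989), 829--850.

\bibitem[CLP]{CLP} P.-Y.~Chan, M.-C.~Lee and L.~T.~Peachey, \emph{Expanding Ricci solitons coming out of weakly PIC1 metric cones}, arXiv:2404.12755.

\bibitem[Ch]{Ch} O.~Chodosh, \emph{Expanding Ricci solitons asymptotic to cones}, arXiv:1303.2983.

\bibitem[DOS]{DOS} A.~Deruelle, T.~Ozuch and F.~Schulze, \emph{Non self-similar solutions to the Ricci flow coming out of metric cones}, arXiv:2611.16976.

\bibitem[Fr]{Fr} A.~Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. \textbf{7} (1958), 43--59.

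\bibitem[GLPS]{GLPS} G.~W.~Gibbons, H.~L\"u, C.~N.~Pope and K.~S.~Stelle, \emph{Supersymmetric domain walls from metrics of special holonomy}, arXiv:hep-th/0108191.

\bibitem[HJN]{HJN} M.~Haskins, R.~Juneman and J.~Nordstr\"om, \emph{\Sp-invariant expanders and shrinkers in Laplacian flow}, arXiv:2501.05437.

\bibitem[HKP]{HKP} M.~Haskins, I.~Khan and A.~Payne, \emph{Uniqueness of asymptotically conical gradient shrinking solitons in \gtwo-Laplacian flow}, arXiv:2210.07954.

\bibitem[HN]{HN} M.~Haskins and J.~Nordstr\"om, \emph{Cohomogeneity-one solitons in Laplacian flow: local, smoothly-closing and steady solitons}, arXiv:2112.09095.

\bibitem[Hi]{Hi} N.~Hitchin, \emph{The geometry of three-forms in six and seven dimensions}, arXiv:math/0010054.

\bibitem[KL]{KL} S.~Karigiannis and J.~Lotay, \emph{Deformation theory of \gtwo{} conifolds}, arXiv:1212.6457.

\bibitem[Kh]{Kh} I.~Khan, \emph{\gtwo-Laplacian flow on complete asymptotically conical manifolds}, arXiv:2608.26042.

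\bibitem[LSU]{LSU} O.~A.~Lady\v{z}enskaja, V.~A.~Solonnikov and N.~N.~Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Transl. Math. Monogr. 23, Amer. Math. Soc., 1968.

\bibitem[LW]{LW} J.~Lotay and Y.~Wei, \emph{Laplacian flow for closed \gtwo{} structures: Shi-type estimates, uniqueness and compactness}, arXiv:1504.07367.

\bibitem[SS]{SS} F.~Schulze and M.~Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, arXiv:1008.1408.

\end{thebibliography}

\end{document}
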